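\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide,amssymb,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\hrho}{\hat\rho}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
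\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ricci bounds up to the critical temperature]{Discrete Ricci curvature bounds for spin systems up to the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finite-range spin system on $\Z^d$ satisfies the Dobrushin--Shlosman mixing condition if and only if it admits a heat-bath dynamics with bounded blocks and uniformly positive entropic Ricci curvature. For the Ising model this happens exactly above the critical temperature. We also determine the asymptotic curvature of the single-site dynamics for the Ising model on regular graphs of large degree, at every temperature above the mean-field critical one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a diffusion, positive Ricci curvature is a local condition from which many global estimates follow, with constants that do not depend on the dimension. It can be expressed through the generator, as in the work of Bakry and \'Emery \cite{BE85}, or as uniform convexity of the entropy along optimal transport, as in the work of Lott--Villani \cite{LV09} and Sturm \cite{S06}. Independence of the dimension makes curvature a natural tool for large interacting systems.

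For Markov chains there are several inequivalent substitutes; see \cite{KLMP} for a comparison. Ollivier's coarse curvature \cite{Oll09} measures the contraction of couplings. We work with the \emph{entropic} curvature of Erbar, Maas and Mielke \cite{Ma11,EM12,Mie13}, which keeps the convexity of the entropy as its definition. The known lower bounds for it rely on one-dimensional structure, on symmetry, or on a small interaction. Our purpose is to show that entropic curvature extends beyond the perturbative regime, and that it locates phase transitions exactly.

\subsection{Entropic Ricci curvature}

Consider an irreducible generator $L$ on a finite set $\cX$, reversible for a probability measure $\pi$. Put $P_t=e^{tL}$ and $\cE(f,g)=-\pi[fLg]$, and let $\cH(\rho)=\pi[\rho\log\rho]$ be the entropy of a probability density $\rho$. The semigroup is the gradient flow of $\cH$ for a transport metric $\cW$, recalled in Section \ref{sec:prelim}. One writes $\Ric(L)\ge\kappa$ if $\cH$ is $\kappa$-convex along the geodesics of $\cW$.

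By \cite{EM12}, such a bound yields the contraction and HWI inequalities
\begin{equation}\label{eq:consequences}
 \cW(P_t\rho,P_t\sigma)\le e^{-\kappa t}\cW(\rho,\sigma),\qquad
 \cH(\rho)\le \cW(\rho,1)\sqrt{\cE(\rho,\log\rho)}-\frac\kappa2\cW(\rho,1)^2 .
\end{equation}
It also gives
\begin{equation}\label{eq:chain}
 \kappa\le\alpha/2\le\lambda ,
\end{equation}
where $\lambda$ is the spectral gap and $\alpha$ is the best constant in the modified logarithmic Sobolev inequality (MLSI) $\alpha\cH(\rho)\le\cE(\rho,\log\rho)$.

Erbar, Maas and Tetali \cite{EMT15} called for sharp curvature bounds in concrete models. Apart from birth--death chains \cite{Mie13} and products \cite{EM12}, the results for interacting systems are mainly of two kinds.
\begin{itemize}
\item For highly symmetric chains one can split the Hessian of the entropy into contributions of small subgraphs. This was done in \cite{EMT15} for the Bernoulli--Laplace and random transposition models.
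\item Small perturbations of symmetric or product chains were treated by Fathi--Maas \cite{FM16}, by Erbar--Henderson--Menz--Tetali \cite{EHMT17}, and by Pedrotti \cite{Pe25}. The last two papers cover Ising models on lattices and on the complete graph at sufficiently high temperature.
\end{itemize}
To our knowledge, no bound for these particle systems has reached a critical point.

We study \emph{heat-bath dynamics}. Given a measure $\pi$ on spin configurations and a family of sets of sites $(B_i)$, called blocks, let $E_i$ be the conditional expectation given the spins outside $B_i$, and set
\begin{equation}\label{eq:L}
 L=\sum_i(E_i-I).
\end{equation}
Thus each block is resampled at rate one.

\subsection{Lattice spin systems}

Let $S$ be a finite set, and equip $\Z^d$ with the supremum norm. An interaction of range $r$ is a uniformly bounded family of functions $\Phi_A:S^A\to\R$, indexed by the sets $A\subset\Z^d$ of diameter at most $r$. Translation invariance is not required. The Gibbs measure on $S^\Lambda$, for a finite set $\Lambda$ and a boundary condition $\omega\in S^{\Z^d}$, is
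\[
 \pi_\Lambda^\omega(x)\propto\exp\Big(-\sum_{A\cap\Lambda\ne\emptyset}\Phi_A(x_\Lambda\,\omega_{\Lambda^c})\Big).
\]
The interaction is \emph{strongly mixing} if there are $K,\gamma>0$ such that
\begin{equation}\label{eq:SM}
 \big|\pi_\Lambda^\omega(x_u=a,\,x_v=b)-\pi_\Lambda^\omega(x_u=a)\,\pi_\Lambda^\omega(x_v=b)\big|\le Ke^{-\gamma|u-v|}
\end{equation}
for all $\Lambda,\omega$, all $u,v\in\Lambda$ and all $a,b\in S$. This is one form of the complete analyticity condition of Dobrushin and Shlosman \cite{DS87}; Lemma \ref{lem:ratio} converts it into the more familiar ratio form.

A family $(B_i)$ of subsets of $\Z^d$ is a \emph{bounded cover} if the diameters of its members are bounded, and each site belongs to at least one and at most a fixed number of them. We write $L_\Lambda^\omega$ for the generator \eqref{eq:L} with measure $\pi_\Lambda^\omega$ and blocks $B_i\cap\Lambda$.

\begin{theorem}[Ricci bound for lattice spin systems]\label{thm:lattice}
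For any finite-range interaction on $\Z^d$ the following are equivalent.
\begin{enumerate}
\item The interaction is strongly mixing.
\item For every $\kappa<\frac12$ there is a bounded cover, formed by the translates of one set along a sublattice, such that $\Ric(L_\Lambda^\omega)\ge\kappa$ for all $\Lambda$ and $\omega$.
\item There are a bounded cover and $\kappa>0$ such that $\Ric(L_\Lambda^\omega)\ge\kappa$ for all $\Lambda$ and $\omega$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ising}
For the nearest-neighbour Ising ferromagnet on $\Z^d$ with zero field and inverse temperature $\beta$, assertions \textup{(2)} and \textup{(3)} hold if and only if $\beta<\beta_c(d)$.
\end{corollary}

Stroock and Zegarli\'nski \cite{SZ92} showed that strong mixing is equivalent to a uniform spectral gap and to a uniform logarithmic Sobolev inequality; see also \cite{LY93,MO94}. Its relation to contracting couplings of block dynamics, and hence to coarse curvature, is explained in \cite{DSVW04}. The new implication in Theorem \ref{thm:lattice} is (1)$\Rightarrow$(2). The MLSI that it yields was known up to the value of the constant \cite{Ce01,DPP02,CP21}. Geodesic convexity and the estimates \eqref{eq:consequences} appear to be new in this regime.

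The proof has two ingredients. The first is a curvature bound for sums of nearly commuting conditional expectations, with constants independent of the block sizes (Theorem \ref{thm:criterion}). Overlapping cubes need not nearly commute, because spins interact near the places where their boundaries cross. The second ingredient is therefore a cover in which $B_i\setminus B_j$ is far from $B_j\setminus B_i$ for \emph{every} pair of blocks (Lemma \ref{lem:cover}).

We measure the failure to commute by the coefficient used in the two-block entropy estimates of \cite{Ce01,DPP02}. There it enters a recursion over scales, whereas here one scale suffices. For spectral gaps in one dimension, a one-scale argument with nearly commuting projections goes back to \cite{FNW92}.

\subsection{Single-site dynamics for the Ising model}

Let $J$ be a real symmetric $n\times n$ matrix with zero diagonal, and let
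\[
 \pi(x)\propto\exp\Big(\sum_{i<j}J_{ij}x_ix_j\Big),\qquad x\in\{-1,1\}^n .
\]
The Glauber dynamics $L_J$ is the generator \eqref{eq:L} with $B_i=\{i\}$. Set
\[
 D_1=\max_i\sum_j|J_{ij}|,\qquad D_2=\max_i\sum_jJ_{ij}^2 .
\]
When the individual couplings are small, single-site updates already have positive curvature up to the Dobrushin threshold $D_1=1$.

\begin{theorem}[Ricci bound for Glauber dynamics]\label{thm:glauber}
There is a universal constant $C>0$ such that
\[
 \Ric(L_J)\ge 1-D_1-CD_2
\]
whenever the right-hand side is nonnegative.
\end{theorem}

No assumption is made on the underlying graph or on the signs of the couplings. For ferromagnets on regular graphs the bound is asymptotically exact.

\begin{corollary}\label{cor:regular}
Fix $0\le\beta<1$, and let $J$ be $\beta/\Delta$ times the adjacency matrix of a $\Delta$-regular graph. As $\Delta\to\infty$, the optimal constants $\kappa$, $\alpha/2$ and $\lambda$ of $L_J$ all converge to $1-\beta$, uniformly in the graph.
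\end{corollary}

The complete graph gives the Curie--Weiss model. Its gap is exponentially small for $\beta>1$ (see \cite{LLP10}), so the threshold is optimal. Erbar, Fathi and Schlichting \cite{EFS20} obtained positive curvature for all $\beta<1$ for a limiting mean-field equation of this model. That is a statement about measures on two points, while Corollary \ref{cor:regular} concerns all densities on $\{-1,1\}^n$. An MLSI of the right order is known in this regime \cite{AJKPV}; the corollary identifies its asymptotic constant.

Single-site updates cannot replace the blocks of Theorem \ref{thm:lattice}, even for $d=1$, as Lemma \ref{lem:negative} shows. We do not know whether the family of all translates of a large cube would do.

\section{Preliminaries on entropic curvature}\label{sec:prelim}

\subsection{The transport metric}

Write $L\psi(x)=\sum_yQ(x,y)\nabla\psi(x,y)$, where $\nabla\psi(x,y)=\psi(y)-\psi(x)$. Let $\theta(s,t)=\int_0^1s^{1-p}t^p\dd p$ be the logarithmic mean. Put $\hrho(x,y)=\theta(\rho(x),\rho(y))$ and
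\[
 \cA(\rho,\psi)=\frac12\sum_{x,y}\pi(x)Q(x,y)\,\hrho(x,y)\,\nabla\psi(x,y)^2 .
\]
Then $\cW(\rho_0,\rho_1)^2$ is the infimum of $\int_0^1\cA(\rho_t,\psi_t)\dd t$ over the curves of probability densities from $\rho_0$ to $\rho_1$ which solve
\[
 \partial_t\rho_t(x)+\sum_yQ(x,y)\,\hrho_t(x,y)\,\nabla\psi_t(x,y)=0 .
\]
The bound $\Ric(L)\ge\kappa$ means that every constant speed geodesic satisfies
\[
 \cH(\rho_t)\le(1-t)\cH(\rho_0)+t\cH(\rho_1)-\frac\kappa2t(1-t)\cW(\rho_0,\rho_1)^2 .
\]

\subsection{The Hessian of the entropy}

For $\rho>0$ let $\hrho_k(x,y)=\partial_k\theta(\rho(x),\rho(y))$, $k=1,2$. Omitting the argument $(x,y)$, define
\begin{equation}\label{eq:B}
 \cB(\rho,\psi)=\frac12\sum_{x,y}\pi(x)Q(x,y)\Big[\frac12\big(\hrho_1L\rho(x)+\hrho_2L\rho(y)\big)(\nabla\psi)^2-\hrho\,\nabla\psi\,\nabla L\psi\Big].
\end{equation}

\begin{theorem}[Erbar--Maas \cite{EM12}]\label{thm:EM}
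One has $\Ric(L)\ge\kappa$ if and only if $\cB(\rho,\psi)\ge\kappa\cA(\rho,\psi)$ for all $\rho:\cX\to(0,\infty)$ and $\psi:\cX\to\R$.
\end{theorem}

The function $\theta$ is symmetric, increasing, concave and homogeneous of degree one. We need four further facts.

\begin{lemma}[Properties of the logarithmic mean]
For $s,t,u,v>0$ and $0<p<1$,
\begin{align}
 s\,\partial_1\theta(s,t)+t\,\partial_2\theta(s,t)&=\theta(s,t),\label{eq:t1}\\
 u\,\partial_1\theta(s,t)+v\,\partial_2\theta(s,t)&\ge\theta(u,v),\label{eq:t2}\\
 \partial_1\theta(s,t)+\partial_2\theta(s,t)&=\theta(s,t)^2/(st)\ \ge\ 1,\label{eq:t3}\\
 4p(1-p)\,\theta(u,v)&\le pu+(1-p)v.\label{eq:t4}
\end{align}
\end{lemma}

\begin{proof}
Homogeneity and concavity give \eqref{eq:t1} and \eqref{eq:t2}. The identity in \eqref{eq:t3} follows by differentiating $\theta=(s-t)/\log(s/t)$, and the inequality is \eqref{eq:t2} with $u=v=1$.

Write $\theta_k=\partial_k\theta(s,t)$. By \eqref{eq:t1} and \eqref{eq:t3}, $4st\,\theta_1\theta_2\le\theta(s,t)^2=st(\theta_1+\theta_2)$. The ratio $\theta_1/\theta_2$ takes all positive values, so we may choose $s,t$ with $p=\theta_1/(\theta_1+\theta_2)$. Then $4p(1-p)(\theta_1+\theta_2)\le1$, and \eqref{eq:t4} follows from \eqref{eq:t2}.
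\end{proof}

\section{A curvature criterion for heat-bath dynamics}\label{sec:crit}

Let $V$ and $S$ be finite, let $\pi$ be a probability measure on $S^V$ with support $\cX$, and let $(B_i)$ be a finite family of subsets of $V$ for which \eqref{eq:L} is irreducible. As in \cite{EMT15}, we separate $\cB$ into on-diagonal and off-diagonal terms. Here the terms are indexed by pairs of blocks instead of pairs of edges.

\subsection{Decomposition over pairs of blocks}

Let $c_i(x,y)=\pi(x)E_i(x,y)$, a symmetric probability measure on $\cX^2$. Define
\[
 \cA_i(\rho;\psi,\phi)=\frac12\sum_{x,y}c_i\,\hrho\,\nabla\psi\,\nabla\phi,\qquad \cA_i(\rho,\phi)=\cA_i(\rho;\phi,\phi).
\]
From now on we fix $\rho>0$ and $\psi$, and abbreviate $\cA_i=\cA_i(\rho,\psi)$.

\begin{lemma}[Decomposition of $\cB$]\label{lem:decomp}
We have $\cA=\sum_i\cA_i$ and $\cB=\sum_{i,j}\cB_{ij}$, where
\begin{align*}
 2\cB_{ij}&=\cT_{ij}+\cA_i-2\cA_i(\rho;\psi,E_j\psi),\\
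 \cT_{ij}&=\frac12\sum_{x,y}c_i\big(\hrho_1E_j\rho(x)+\hrho_2E_j\rho(y)\big)(\nabla\psi)^2 .
\end{align*}
In particular,
\begin{equation}\label{eq:start}
 2\cB_{ij}\ge\cA_i(E_j\rho,\psi)+\cA_i-2\cA_i(\rho;\psi,E_j\psi).
\end{equation}
\end{lemma}

\begin{proof}
Insert $\pi(x)Q(x,y)=\sum_ic_i(x,y)$, valid for $x\neq y$, and $L=\sum_j(E_j-I)$ into \eqref{eq:B}, and use \eqref{eq:t1}. Inequality \eqref{eq:start} follows from \eqref{eq:t2}.
\end{proof}

\subsection{The on-diagonal terms}

With $\Var_i\psi=E_i(\psi^2)-(E_i\psi)^2$, set
\[
 \cR_i=\frac12\sum_{x,y}c_i\,(\hrho_1+\hrho_2)\,E_i\rho(x)\,(\nabla\psi)^2,\qquad
 \cV_i=\frac12\sum_{x,y}c_i\,E_i\rho(x)\,(\nabla\psi)^2=\pi[\rho\Var_i\psi].
\]

\begin{lemma}[On-diagonal terms]\label{lem:on}
We have $2\cB_{ii}=\cA_i+\cR_i$ and $\cV_i\le\cR_i$. Moreover, for every $\delta:\cX\to\R$,
\begin{equation}\label{eq:CS}
 \cA_i(\rho;\psi,\delta)^2\le\cR_i\;\pi[\rho\,\delta^2].
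\end{equation}
\end{lemma}

\begin{proof}
If $c_i(x,y)>0$, then $E_if(x)=E_if(y)$ for every $f$. Hence $\cT_{ii}=\cR_i$ and $\cA_i(\rho;\psi,E_i\psi)=0$, which proves the identity. By \eqref{eq:t3} we have $\cV_i\le\cR_i$ and $\hrho^2=\rho(x)\rho(y)(\hrho_1+\hrho_2)$. The Cauchy--Schwarz inequality then gives
\[
 \cA_i(\rho;\psi,\delta)^2\le\cR_i\cdot\frac12\sum_{x,y}c_i\,\frac{\rho(x)\rho(y)}{E_i\rho(x)}\,(\nabla\delta)^2
 =\cR_i\;\pi\Big[\rho\,\delta^2-\frac{(E_i(\rho\delta))^2}{E_i\rho}\Big].\qedhere
\]
\end{proof}

Estimate \eqref{eq:CS} involves no lower bound on the transition rates. This is why the size of the blocks will not appear in the criterion.

\subsection{An off-diagonal bound for nearly commuting blocks}\label{sec:off}

Let $i\ne j$, and condition on the spins outside $B_i\cup B_j$. Denote by $a$ the configuration on $B_i\setminus B_j$ and by $b$ the configuration on $B_j\setminus B_i$. Let $p$ and $q$ be their conditional laws, and write their joint conditional law as
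\[
 k(a,b)\,p(a)\,q(b).
\]
Define $\eps_{ij}=\eps_{ji}$ as the maximum of $|k(a,b)-1|$ over all conditionings and all $a,b$ with $p(a)q(b)>0$. If $\eps_{ij}=0$, then $E_i$ and $E_j$ commute.

\begin{lemma}[Off-diagonal bound]\label{lem:off}
If $\eps_{ij}\le\frac15$, then
\[
 2\cB_{ij}\ge-5\eps_{ij}\cA_i-2\eps_{ij}(\cR_i+\cR_j).
\]
\end{lemma}

\begin{proof}
Each quantity in the statement is an average of the same quantity for the conditioned measures. We may therefore fix the spins outside $B_i\cup B_j$. Then $E_i$ is the conditional expectation given $b$, and $E_j$ is the conditional expectation given $a$.

Write $\eps=\eps_{ij}$, and let $\bar\rho(a,b)$ and $\bar\psi(a,b)$ be the conditional means of $\rho$ and $\psi$ given $(a,b)$. Set
\begin{gather*}
 \sigma(a)=E_j\rho(a)=\sum_bq(b)k(a,b)\bar\rho(a,b),\qquad \phi(a)=\sum_bq(b)\bar\psi(a,b),\\
 \cD=\frac12\sum_{a,a'}p(a)p(a')\,\theta\big(\sigma(a),\sigma(a')\big)\big(\phi(a')-\phi(a)\big)^2 .
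\end{gather*}
Under $c_i$, the configurations $x$ and $y$ have components $(a,b)$ and $(a',b)$ with probability $p(a)p(a')q(b)k(a,b)k(a',b)$. Given these, they have laws $\pi(\cdot\mid a,b)$ and $\pi(\cdot\mid a',b)$.

We apply Jensen's inequality given $(a,a',b)$, use $k\ge1-\eps$, and apply Jensen's inequality again with respect to $q$. The result is
\begin{equation}\label{eq:lower}
 \cA_i(E_j\rho,\psi)\ge(1-\eps)^2\,\cD .
\end{equation}
Next, the conditional mean of $\hrho(x,y)$ given $(a,a',b)$ is at most $\theta(\bar\rho(a,b),\bar\rho(a',b))$. Monotonicity, homogeneity and concavity of $\theta$ give
\begin{align*}
 &\sum_bq(b)k(a,b)k(a',b)\,\theta\big(\bar\rho(a,b),\bar\rho(a',b)\big)\\
 &\qquad\le(1+\eps)\sum_bq(b)\,\theta\big((k\bar\rho)(a,b),(k\bar\rho)(a',b)\big)
 \le(1+\eps)\,\theta\big(\sigma(a),\sigma(a')\big).
\end{align*}
Therefore
\begin{equation}\label{eq:upper}
 \cA_i(\rho,\phi)\le(1+\eps)\,\cD .
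\end{equation}

It remains to control $\delta=E_j\psi-\phi$. Since $\sum_bq(b)(k(a,b)-1)=0$, we have
\[
 \delta(a)=\sum_bq(b)\big(k(a,b)-1\big)\big(\bar\psi(a,b)-E_j\psi(a)\big).
\]
Cauchy--Schwarz yields $\delta^2\le\frac{\eps^2}{1-\eps}\Var_j\psi\le4\eps^2\Var_j\psi$. Hence, by Lemma \ref{lem:on},
\begin{equation}\label{eq:error}
 2|\cA_i(\rho;\psi,\delta)|\le4\eps\sqrt{\cR_i\cV_j}\le2\eps(\cR_i+\cR_j).
\end{equation}

Put $\eta=(1-\eps)^2/(1+\eps)$. Combining \eqref{eq:start} with \eqref{eq:lower}--\eqref{eq:error} and completing the square, we obtain
\begin{align*}
 2\cB_{ij}&\ge\eta\,\cA_i(\rho,\phi)-2\cA_i(\rho;\psi,\phi)+\cA_i-2\eps(\cR_i+\cR_j)\\
 &\ge-(\eta^{-1}-1)\cA_i-2\eps(\cR_i+\cR_j).
\end{align*}
Finally, $\eta^{-1}-1=\eps(3-\eps)/(1-\eps)^2\le5\eps$ for $\eps\le\frac15$.
\end{proof}

\begin{theorem}[Criterion for heat-bath dynamics]\label{thm:criterion}
If $\bar\eps:=\max_i\sum_{j\ne i}\eps_{ij}\le\frac15$, then
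\[
 \Ric(L)\ge\frac{1-5\bar\eps}{2}.
\]
\end{theorem}

\begin{proof}
Summing the bounds of Lemmas \ref{lem:on} and \ref{lem:off} gives
\[
 2\cB\ge(1-5\bar\eps)\sum_i\cA_i+(1-4\bar\eps)\sum_i\cR_i\ge(1-5\bar\eps)\cA .
\]
Now apply Theorem \ref{thm:EM}.
\end{proof}

\begin{remark}
For a single conditional expectation the bound $\frac12$ is known \cite{Mie13}; see \cite{WZ21} for noncommutative versions and for sums of commuting generators. The constant cannot be increased. Indeed, take one block and the uniform measure on $N$ states. The density proportional to $1+\sqrt N\,\mathbf 1_{\{x\}}$ shows that $\alpha\le1+o(1)$ as $N\to\infty$, and \eqref{eq:chain} applies.
\end{remark}

\section{Lattice spin systems}\label{sec:lattice}

We first construct the blocks. The rule used below is a version of the barycentric subdivision of the nerve of a cover, a standard device in dimension theory.

\begin{lemma}[A locally nested cover]\label{lem:cover}
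Let $N\ge1$ be an integer and $M=2^{d+1}N$. There is a set $B_0\subset(-M,M)^d\cap\Z^d$ whose translates $B_i=B_0+Mi$, $i\in\Z^d$, form a bounded cover and satisfy
\[
 |v-w|\ge N\qquad\text{for all } i,j \text{ and all } v\in B_i\setminus B_j,\ w\in B_j\setminus B_i .
\]
\end{lemma}

\begin{proof}
Consider the $1$-Lipschitz functions $f_i(v)=(M-|v-Mi|)_+$. For each $v$, at most $2^d$ of the numbers $f_i(v)$ are positive, and the largest is at least $M/2$. List the positive ones in decreasing order and append a zero. Two consecutive entries differ by at least $M/2^{d+1}=N$. Let $I(v)$ be the set of indices that precede the first such gap. Then $1\le|I(v)|\le2^d$, and
\[
 f_i(v)\ge f_j(v)+N\qquad\text{for } i\in I(v),\ j\notin I(v).
\]
Define $B_i=\{v:i\in I(v)\}$. These sets form a bounded cover, $B_0\subset(-M,M)^d$, and $B_i=B_0+Mi$ because $I(v+Mi)=I(v)+i$. If $v\in B_i\setminus B_j$ and $w\in B_j\setminus B_i$, then
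\[
 2N\le f_i(v)-f_j(v)+f_j(w)-f_i(w)\le2|v-w|.\qedhere
\]
\end{proof}

The next estimate is of a classical type \cite{DS87}. We include its proof.

\begin{lemma}[Ratio mixing]\label{lem:ratio}
Assume \eqref{eq:SM}. There is a constant $K'$ such that for all $\Lambda,\omega$, all disjoint $U,W\subset\Lambda$, and all $a\in S^U$, $b\in S^W$,
\[
 \bigg|\log\frac{\pi_\Lambda^\omega(x_U=a,\,x_W=b)}{\pi_\Lambda^\omega(x_U=a)\,\pi_\Lambda^\omega(x_W=b)}\bigg|\le K'|U||W|\,e^{-\gamma\dist(U,W)} .
\]
\end{lemma}

\begin{proof}
The interaction is bounded and has finite range, so all single-site conditional probabilities are at least some $p_0>0$. For $u\ne v$, both terms on the left of \eqref{eq:SM} are then at least $p_0^2$. Their logarithms thus differ by at most $p_0^{-2}Ke^{-\gamma|u-v|}$.

Let $P(a,b)=\pi_\Lambda^\omega(x_U=a,\,x_W=b)$, and consider
\[
 \Gamma=\log\frac{P(a,b)P(a',b')}{P(a,b')P(a',b)} .
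\]
Suppose first that $a,a'$ differ only at $u$ and that $b,b'$ differ only at $v$. Then $\Gamma$ is the same expression for the law of $(x_u,x_v)$ under a Gibbs measure in the volume $(\Lambda\setminus(U\cup W))\cup\{u,v\}$. The one-site marginals cancel, and so $|\Gamma|\le4p_0^{-2}Ke^{-\gamma|u-v|}$.

In general, change $a$ into $a'$ and $b$ into $b'$ one site at a time. This writes $\Gamma$ as a sum of at most $|U||W|$ terms of the preceding kind. Hence
\[
 |\Gamma|\le4p_0^{-2}K|U||W|e^{-\gamma\dist(U,W)}.
\]
The ratio in the statement equals $\sum_{a',b'}P(a,b)P(a',b')\big/\sum_{a',b'}P(a,b')P(a',b)$, so its logarithm obeys the same bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
(1)$\Rightarrow$(2). Take the cover of Lemma \ref{lem:cover} with $N>r$, and consider the blocks $B_i\cap\Lambda$. They cover $\Lambda$ and $\pi_\Lambda^\omega$ has full support, so the dynamics is irreducible. Conditioning on the spins outside two blocks produces a Gibbs measure in their union.

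If $|i-j|\ge3$, the two blocks are at distance greater than $r$. They are then conditionally independent, and $\eps_{ij}=0$. For the other pairs, Lemmas \ref{lem:cover} and \ref{lem:ratio} give $|\log k|\le K'(2M)^{2d}e^{-\gamma N}$. Consequently
\[
 \bar\eps\le5^d\Big(\exp\big(K'(2^{d+2}N)^{2d}e^{-\gamma N}\big)-1\Big).
\]
The right-hand side does not depend on $\Lambda$ or $\omega$, and it tends to zero as $N\to\infty$. Theorem \ref{thm:criterion} gives (2).

The implication (2)$\Rightarrow$(3) is immediate.

(3)$\Rightarrow$(1). By \eqref{eq:chain} the spectral gap is at least $\kappa$, and we follow the usual argument based on finite speed of propagation (cf.\ \cite{SZ92}). Suppose that the blocks have diameter at most $R$ and that each site lies in at most $m$ of them. For $f=\mathbf 1_{\{x_u=a\}}$ and $g=\mathbf 1_{\{x_v=b\}}$,
\begin{equation}\label{eq:cov}
 \Cov(f,g)=\int_0^\infty\cE(f,P_tg)\dd t=\sum_{i:\,u\in B_i}\int_0^\infty\pi_\Lambda^\omega\big[f\,(P_tg-E_iP_tg)\big]\dd t .
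\end{equation}
The gap bounds each integrand on the right by $e^{-\kappa t}$ in absolute value.

For a second bound, start two copies of the dynamics from configurations that agree outside $B_i$. Use the same clocks, and use the same update whenever the copies agree at all sites within distance $r$ of the updated block. Let $Z_t$ be the sum of $e^{-|w-v|}$ over the sites $w$ where the copies differ at time $t$.

An update can increase $Z_t$ only if its block is within distance $r$ of such a site $w$, and the increase is then at most $(R+1)^de^{R+r}e^{-|w-v|}$. With $c=m(2r+1)^d(R+1)^de^{R+r}$, Gronwall's lemma gives
\[
 \mathbb EZ_t\le e^{ct}Z_0\le c\,e^{ct-|u-v|}.
\]
This bounds the probability of a disagreement at $v$, and hence each integrand in \eqref{eq:cov}. Splitting the integrals at $t=|u-v|/(2c)$, we find
\[
 |\Cov(f,g)|\le m\big(e^{-|u-v|/2}+\kappa^{-1}e^{-\kappa|u-v|/(2c)}\big),
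\]
which implies \eqref{eq:SM}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ising}]
Ding, Song and Sun \cite{DSS23} proved that for an Ising ferromagnet on a finite graph, the covariance of two spins in an arbitrary external field is at most their correlation in zero field. The covariance is nonnegative by the FKG inequality. A boundary condition acts as an external field. For $\beta<\beta_c$, the zero-field correlations with free boundary decay exponentially, uniformly in the volume, by \cite{ABF87} and Griffiths' inequality. This proves \eqref{eq:SM}.

Conversely, assume \eqref{eq:SM}. Lemma \ref{lem:ratio}, with $U$ fixed and $W$ the boundary of a large box, shows that the infinite-volume Gibbs measure is unique. Thus $\beta\le\beta_c$, and the two-point function decays exponentially. At $\beta_c$ the two-point function is not summable \cite{Si80}, so $\beta<\beta_c$.
\end{proof}

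\begin{remark}
Martinelli and Olivieri \cite{MO94} require mixing only in unions of cubes from a fixed tiling. Regarding the configuration in each cube as one spin, we obtain Theorem \ref{thm:lattice} for this weaker condition and these volumes.
\end{remark}

\section{Single-site dynamics for the Ising model}\label{sec:glauber}

Theorem \ref{thm:criterion} applies to single sites only when $D_1$ is small. To reach $D_1=1$ we keep a signed first-order term in each $\cB_{ij}$. Summed over $j$, these terms combine into the local field $h_i(x)=\sum_jJ_{ij}x_j$.

Let $F_i$ be the set of edges $e=\{x^+,x^-\}$ of the cube in direction $i$, where $x_i^\pm=\pm1$. The field $h_i$ and the spins $x_j$, $j\ne i$, are constant on $e$; we call their values $h_e$ and $x_j(e)$. Set
\[
 c_e=c_i(x^+,x^-),\qquad \theta_e=\hrho(x^+,x^-),\qquad g_e=\psi(x^+)-\psi(x^-),\qquad A_e=c_e\theta_eg_e^2,
\]
so that $\cA_i=\sum_{e\in F_i}A_e$. Further, let
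\[
 \vartheta(t)=\theta(e^t,e^{-t})=\frac{\sinh t}{t},\qquad \ell=\frac{\vartheta'}{\vartheta},\qquad
 t_e=\frac12\log\frac{\rho(x^+)}{\rho(x^-)},\qquad z_e=\ell(t_e)+\tanh h_e .
\]
By homogeneity and \eqref{eq:t1},
\begin{equation}\label{eq:ell}
 \rho(x^+)\,\hrho_1(x^+,x^-)=\frac{1+\ell(t_e)}2\,\theta_e,\qquad
 \rho(x^-)\,\hrho_2(x^+,x^-)=\frac{1-\ell(t_e)}2\,\theta_e .
\end{equation}
In particular $|\ell|\le1$. The next lemma is an interacting version of the bound for squares in \cite{EMT15}.

\begin{lemma}[Off-diagonal bound for two spins]\label{lem:square}
There is a universal constant $C>0$ such that, if $D_1\le1$ and $i\ne j$, then
\[
 2\cB_{ij}\ge\sum_{e\in F_i}A_e\Big(J_{ij}\,x_j(e)\,z_e-|J_{ij}|\big(1+\tfrac14z_e^2\big)\Big)-|J_{ij}|\,\cV_j-CJ_{ij}^2(\cA_i+\cV_j).
\]
\end{lemma}

\begin{proof}
We fix all spins except $a=x_i$ and $b=x_j$, use the notation $p,q,k$ of Section \ref{sec:off}, and write $J=J_{ij}$. Since $D_1\le1$, the four states have probabilities bounded below by a universal constant. All constants in $O(\cdot)$ are universal; in particular they do not depend on $\rho$ or $\psi$.

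Let $m,m'$ be the means of $a,b$, and let $s=1-m^2$ and $s'=1-m'^2$. The function $k-1$ is $O(J)$ and has mean zero in each variable. Hence
\[
 k(a,b)=1+\xi(a-m)(b-m')
\]
with $\xi=O(J)$. From $4J=\sum_{a,b}ab\log k(a,b)$ we get $\xi=J+O(J^2)$.

We label the two edges in direction $i$ by $b$. Then $\tanh h_b=m+O(J)$, and
\begin{equation}\label{eq:cb}
 c_b=\frac s4\,q(b)k(+,b)k(-,b)=\frac s4\,q(b)\big(1-2Jm(b-m')+O(J^2)\big).
\end{equation}
With $\sigma=E_j\rho$ and $G=E_j\psi(+)-E_j\psi(-)$, inequality \eqref{eq:start} reads
\begin{equation}\label{eq:start2}
 2\cB_{ij}\ge\theta\big(\sigma(+),\sigma(-)\big)\sum_bc_bg_b^2+\sum_bc_b\theta_b\big(g_b^2-2g_bG\big).
\end{equation}

\emph{Step 1: splitting $G$.} Let $g'_a=\psi(a,+)-\psi(a,-)$. Since $q(b)(b-m')=bs'/2$, the formula for $k$ gives
\[
 G=\sum_bq(b)g_b+\xi s'\sum_ap(-a)g'_a .
\]
Introduce the probability vector $\nu(a)=p(a)\sigma(a)/Z$, where $Z=\sum_ap(a)\sigma(a)$ is the mean of $\rho$ on the square. The relation $g'_+-g'_-=g_+-g_-$ allows us to write
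\[
 G=\bar g+\xi s'\sum_a\nu(a)g'_a,\qquad \bar g=\sum_bw_bg_b,\qquad w_b=q(b)+b\,\xi s'\big(p(-)-\nu(+)\big).
\]

\emph{Step 2: the contribution of $\bar g$.} Let $\Sigma=\sum_bw_b^2/c_b$, so that $\sum_bc_bg_b^2\ge\bar g^2/\Sigma$. We have $w_b=q(b)+O(J)$, $\sum_bw_b=1$ and $\sum_bq(b)(b-m')=0$. Thus $\Sigma$ is bounded above and away from zero, and by \eqref{eq:cb} its first-order terms cancel:
\[
 \Sigma=\frac4s\big(1+O(J^2)\big).
\]
By concavity, $\theta(\sigma(+),\sigma(-))\ge\sum_bq(b)\tilde\theta_b$, where $\tilde\theta_b=\theta((k\rho)(+,b),(k\rho)(-,b))$. Expanding the powers of $k$ in the integral formula for $\theta$ and using \eqref{eq:ell}, we find
\[
 \tilde\theta_b=\theta_b\Big(1+J(b-m')\big(\ell(t_b)-m\big)+O(J^2)\Big).
\]
The first term in \eqref{eq:start2} is therefore at least $\bar g^2\sum_b\eta_bc_b\theta_b$, with
\[
 \eta_b=\frac{q(b)\tilde\theta_b}{\Sigma\,c_b\theta_b}=1+J(b-m')z_b+O(J^2).
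\]
The numbers $\eta_b$ are bounded away from zero, since $\tilde\theta_b\ge\theta_b\min k$. As $\eta_b\bar g^2-2g_b\bar g\ge-g_b^2/\eta_b$, we arrive at
\begin{equation}\label{eq:main}
 2\cB_{ij}\ge\sum_bA_b\big(J(b-m')z_b+O(J^2)\big)-2X,\qquad
 X=\xi s'\Big(\sum_bc_b\theta_bg_b\Big)\Big(\sum_a\nu(a)g'_a\Big).
\end{equation}

\emph{Step 3: the term $X$.} Applying \eqref{eq:t4} to the conditional law of $a$ given $b$ shows that $\sum_bc_b\theta_b\le Z/4$. Moreover,
\[
 \cV_j=\frac{s'}4\sum_ap(a)\sigma(a)\,k(a,+)k(a,-)\,(g'_a)^2 .
\]
Cauchy--Schwarz in both factors of $X$ gives
\[
 X^2\le\xi^2s'^2\cdot\frac Z4\cA_i\cdot\frac1Z\sum_ap(a)\sigma(a)(g'_a)^2\le\xi^2\big(1+O(|J|)\big)\,s'\cA_i\cV_j .
\]
Hence $2|X|\le(|J|+O(J^2))(s'\cA_i+\cV_j)$. We insert this into \eqref{eq:main} and conclude with the inequality
\[
 Jm'z_b+|J|(1-m'^2)\le|J|\big(1+\tfrac14z_b^2\big).\qedhere
\]
\end{proof}

After summation, everything reduces to an inequality on a single edge.

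\begin{lemma}[One-edge inequality]\label{lem:edge}
Let $t\in\R$, $|h|\le1$ and $0\le D\le1$. Write $\vartheta=\vartheta(t)$, $z=\ell(t)+\tanh h$ and $R=\cosh(t+h)/\cosh h$. Then
\[
 1+\vartheta R+hz-D\Big(1+\frac{z^2}4+\frac R\vartheta\Big)\ge2(1-D).
\]
\end{lemma}

\begin{proof}
The partial fraction expansion of $\coth$ gives $\ell(t)=\coth t-1/t=\sum_{k\ge1}2t/(t^2+y_k^2)$, where the $y_k$ are the positive zeros of the sine function. Thus $\ell'\le\sum_k2/y_k^2=\frac13$. It follows that the even function $\log\vartheta-\frac32\ell^2$ has derivative $\ell(1-3\ell')\ge0$ on $[0,\infty)$, and so
\[
 \log\vartheta\ge\tfrac32\ell^2 .
\]
Put $\tau=\tanh h$. For $|h|\le1$ we have $h\tau\ge\tau^2$ and $h\tau\ge h^2\tanh1\ge\frac34h^2$. Also $R\ge1/\cosh h$, whence $R\ge\frac12$ and $\log R\ge-h^2/2$.

The claim is affine in $D$, so it suffices to check the two endpoints. For $D=0$,
\[
 \vartheta R-1+hz\ge\log(\vartheta R)+h\ell+h\tau\ge\tfrac32\ell^2+h\ell+\tfrac14h^2\ge0 .
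\]
For $D=1$ we use $\vartheta-1/\vartheta\ge2\log\vartheta$ and $z^2\le2\ell^2+2h\tau$ to get
\[
 \Big(\vartheta-\frac1\vartheta\Big)R+hz-\frac{z^2}4\ge\ell^2+h\ell+\tfrac12h\tau\ge\ell^2+h\ell+\tfrac38h^2\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glauber}]
Let $C$ be the constant of Lemma \ref{lem:square}, and assume that $D=D_1+CD_2\le1$. For $e\in F_i$, let $\vartheta_e$ and $R_e$ be the quantities of Lemma \ref{lem:edge} at $(t_e,h_e)$. On this edge, $E_i\rho=\theta_eR_e/\vartheta_e$, and $\hrho_1+\hrho_2=\vartheta_e^2$ by \eqref{eq:t3}. Therefore
\[
 \cR_i=\sum_{e\in F_i}A_e\,\vartheta_eR_e,\qquad \cV_i=\sum_{e\in F_i}A_e\,\frac{R_e}{\vartheta_e}.
\]
We sum the bounds of Lemmas \ref{lem:on} and \ref{lem:square}, using the symmetry of $J$ and the identity $\sum_{j\neq i}J_{ij}x_j(e)=h_e$. This yields
\[
 2\cB\ge\sum_i\sum_{e\in F_i}A_e\Big[1+\vartheta_eR_e+h_ez_e-D\Big(1+\frac{z_e^2}4+\frac{R_e}{\vartheta_e}\Big)\Big].
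\]
Since $|h_e|\le D_1\le1$, Lemma \ref{lem:edge} shows that $\cB\ge(1-D)\cA$. Theorem \ref{thm:EM} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:regular}]
Here $D_1=\beta$ and $D_2\le1/\Delta$, so $\kappa\ge1-\beta-C/\Delta$ for large $\Delta$. By \eqref{eq:chain}, only an upper bound on $\lambda$ is needed. Below, constants may depend on $\beta$.

Let $\psi=\sum_ix_i$ and $f=\sum_i(h_i-\tanh h_i)$. Then $-L\psi=(1-\beta)\psi+f$, and $\Var\psi\ge n$ by Griffiths' inequality. Hence
\[
 \lambda\le\frac{\cE(\psi,\psi)}{\Var\psi}\le1-\beta+\sqrt{\Var(f)/n}.
\]
The fields have mean zero, so the Poincar\'e inequality gives $\pi[h_i^2]\le D_2/\lambda=O(1/\Delta)$. Since $\tanh^2h\le|h|$, flipping $x_j$ changes $f$ by at most $\frac2\Delta\sum_{i\sim j}(|h_i|+2/\Delta)$. A second application of the Poincar\'e inequality yields
\[
 \Var f\le\frac1\lambda\sum_i\pi\big[(|h_i|+2/\Delta)^2\big]=O(n/\Delta).
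\]
Thus $\lambda\le1-\beta+O(\Delta^{-1/2})$.
\end{proof}

We close by showing that Theorem \ref{thm:lattice} fails for the cover by single sites. The one-dimensional Ising model is strongly mixing at every temperature, and yet the following holds.

\begin{lemma}\label{lem:negative}
Consider the Ising model on $\{1,\dots,n\}$ with boundary spins $x_0=x_{n+1}=1$. For every sufficiently large $\beta$, its single-site heat-bath dynamics violates $\Ric\ge0$ for all large $n$.
\end{lemma}

\begin{proof}
Let $\tau=\tanh2\beta$. An update copies a uniformly chosen neighbour with probability $\tau$, and otherwise tosses a fair coin. Let $\varphi$ be the least positive solution of $\sin((n+1)\varphi)=0$, and put $\psi=\sum_i\sin(i\varphi)x_i$. Then $\nabla L\psi=-\mu\nabla\psi$ with $\mu=1-\tau\cos\varphi$. By \eqref{eq:B},
\[
 \partial_t\cA(P_t\rho,\psi)=2\cB(P_t\rho,\psi)-2\mu\cA(P_t\rho,\psi).
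\]
So $\Ric\ge0$ implies $\cA(P_t\rho,\psi)\ge e^{-2\mu t}\cA(\rho,\psi)$.

Choose $\rho$ so that $\rho\pi$ is uniform. The edges with $x_{i-1}\ne x_{i+1}$ alone give $\cA(\rho,\psi)\ge\frac12\sum_i\sin^2(i\varphi)\ge n/4$. On the other hand, $\theta$ is at most the arithmetic mean, so $\cA(P_t\rho,\psi)$ is at most twice the expected total flip rate at time $t$. If $Y_t$ is the number of neighbouring pairs that disagree at that time, then
\[
 \cA(P_t\rho,\psi)\le(1-\tau)n+2\,\mathbb EY_t .
\]

Trace the values of two neighbouring spins backwards in time. They follow independent simple random walks of rate one until they meet, reach the boundary, or encounter a coin toss. Let $u(t)$ be the probability that two such walks on $\Z$, started at neighbours, have not met by time $t$. For fixed $t$ we obtain $\mathbb EY_t\le n\big(u(t)+2(1-\tau)t\big)+o(n)$.

If $\Ric\ge0$ held for infinitely many $n$, it would follow that
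\[
 \tfrac14e^{-2(1-\tau)t}\le(1-\tau)(1+4t)+2u(t).
\]
By recurrence we can fix $t$ with $u(t)\le\frac1{16}$. The inequality then fails once $\tau$ is close enough to $1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABF87} M.~Aizenman, D.~J. Barsky, and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.}, 47:343--374, 1987.

\bibitem{AJKPV} N.~Anari, V.~Jain, F.~Koehler, H.~T. Pham, and T.-D. Vuong. Entropic independence I: Modified log-Sobolev inequalities for fractionally log-concave distributions and high-temperature Ising models. arXiv:2106.04105.

\bibitem{BE85} D.~Bakry and M.~\'Emery. Diffusions hypercontractives. In \emph{S\'eminaire de probabilit\'es XIX}, Lecture Notes in Math. 1123, pages 177--206. Springer, 1985.

\bibitem{CP21} P.~Caputo and D.~Parisi. Block factorization of the relative entropy via spatial mixing. \emph{Comm. Math. Phys.}, 388:793--818, 2021.

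\bibitem{Ce01} F.~Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields}, 120:569--584, 2001.

\bibitem{DPP02} P.~Dai~Pra, A.~M. Paganoni, and G.~Posta. Entropy inequalities for unbounded spin systems. \emph{Ann. Probab.}, 30:1959--1976, 2002.

\bibitem{DSS23} J.~Ding, J.~Song, and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields}, 186:477--492, 2023.

\bibitem{DS87} R.~L. Dobrushin and S.~B. Shlosman. Completely analytical interactions: constructive description. \emph{J. Stat. Phys.}, 46:983--1014, 1987.

\bibitem{DSVW04} M.~Dyer, A.~Sinclair, E.~Vigoda, and D.~Weitz. Mixing in time and space for lattice spin systems: a combinatorial view. \emph{Random Structures Algorithms}, 24:461--479, 2004.

\bibitem{EFS20} M.~Erbar, M.~Fathi, and A.~Schlichting. Entropic curvature and convergence to equilibrium for mean-field dynamics on discrete spaces. \emph{ALEA Lat. Am. J. Probab. Math. Stat.}, 17:445--471, 2020.

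\bibitem{EHMT17} M.~Erbar, C.~Henderson, G.~Menz, and P.~Tetali. Ricci curvature bounds for weakly interacting Markov chains. \emph{Electron. J. Probab.}, 22, paper no.~40, 2017.

\bibitem{EM12} M.~Erbar and J.~Maas. Ricci curvature of finite Markov chains via convexity of the entropy. \emph{Arch. Ration. Mech. Anal.}, 206:997--1038, 2012.

\bibitem{EMT15} M.~Erbar, J.~Maas, and P.~Tetali. Discrete Ricci curvature bounds for Bernoulli--Laplace and random transposition models. \emph{Ann. Fac. Sci. Toulouse Math. (6)}, 24:781--800, 2015.

\bibitem{FNW92} M.~Fannes, B.~Nachtergaele, and R.~F. Werner. Finitely correlated states on quantum spin chains. \emph{Comm. Math. Phys.}, 144:443--490, 1992.

\bibitem{FM16} M.~Fathi and J.~Maas. Entropic Ricci curvature bounds for discrete interacting systems. \emph{Ann. Appl. Probab.}, 26:1774--1806, 2016.

\bibitem{KLMP} S.~Kamtue, S.~Liu, F.~M\"unch, and N.~Peyerimhoff. Entropic curvature not comparable to other curvatures -- or is it? arXiv:2404.04581.

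\bibitem{LLP10} D.~A. Levin, M.~J. Luczak, and Y.~Peres. Glauber dynamics for the mean-field Ising model: cut-off, critical power law, and metastability. \emph{Probab. Theory Related Fields}, 146:223--265, 2010.

\bibitem{LV09} J.~Lott and C.~Villani. Ricci curvature for metric-measure spaces via optimal transport. \emph{Ann. of Math. (2)}, 169:903--991, 2009.

\bibitem{LY93} S.~L. Lu and H.-T. Yau. Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics. \emph{Comm. Math. Phys.}, 156:399--433, 1993.

\bibitem{Ma11} J.~Maas. Gradient flows of the entropy for finite Markov chains. \emph{J. Funct. Anal.}, 261:2250--2292, 2011.

\bibitem{MO94} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region, I and II. \emph{Comm. Math. Phys.}, 161:447--514, 1994.

\bibitem{Mie13} A.~Mielke. Geodesic convexity of the relative entropy in reversible Markov chains. \emph{Calc. Var. Partial Differential Equations}, 48:1--31, 2013.

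\bibitem{Oll09} Y.~Ollivier. Ricci curvature of Markov chains on metric spaces. \emph{J. Funct. Anal.}, 256:810--864, 2009.

\bibitem{Pe25} F.~Pedrotti. Contractive coupling rates and curvature lower bounds for Markov chains. \emph{Ann. Appl. Probab.}, 35, 2025.

\bibitem{Si80} B.~Simon. Correlation inequalities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.}, 77:111--126, 1980.

\bibitem{SZ92} D.~W. Stroock and B.~Zegarli\'nski. The logarithmic Sobolev inequality for discrete spin systems on a lattice. \emph{Comm. Math. Phys.}, 149:175--193, 1992.

\bibitem{S06} K.-Th. Sturm. On the geometry of metric measure spaces, I and II. \emph{Acta Math.}, 196:65--177, 2006.

\bibitem{WZ21} M.~Wirth and H.~Zhang. Complete gradient estimates of quantum Markov semigroups. \emph{Comm. Math. Phys.}, 387:761--791, 2021.

\end{thebibliography}

\end{document}
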